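\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newcommand\demo{\noindent Proof: }
\newcommand\fin{\hfill$\blacktriangleright$\medskip}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\B{\mathbb B}
\newcommand\W{\Omega}
\newcommand\vep{\varepsilon}
\newcommand\vt{\vartheta}
\newcommand\la{\lambda}
\newcommand\mc{\mathcal}
\numberwithin{equation}{section}
\title{The sharp minimum modulus principle\\ for entire functions of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract: } We answer a question of Hayman by finding the best constants in his 1952 theorems on the minimum modulus of entire functions of large or infinite order. For every $\vep>0$, every non-constant entire function satisfies
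$$\log\min_{|z|=r}|f|\ \geq\ -(2+\vep)\log M(r)\,\log\log\log M(r),\qquad M(r):=\max_{|z|=r}|f|,$$
on arbitrarily large circles, and the constant $2$ is optimal. For functions of large order $\rho$, the constant which replaces $\cos\pi\rho$ in the Wiman--Valiron theorem is $-2\log\rho+2\log\log\log\rho+O(1)$. The lower bounds hold for subharmonic functions, and we give versions for plurisubharmonic functions in $\C^n$.
\vskip 0.3cm
\noindent{\bf Mathematics subject classification:} 30D15, 30D20, 31A05, 32U05, 32U25.

\section{Introduction}

The minimum modulus principle bounds a holomorphic function from below, outside a small exceptional set, in terms of its maximum on a larger disc. For an entire function one would like to compare the minimum and the maximum on one and the same circle. How small can the minimum be, compared with the maximum, on {\it all} large circles?

For a subharmonic function $u$ on $\C$, put $M_u(r):=\sup_{|z|=r}u$ and $m_u(r):=\inf_{|z|=r}u$. The question is measured by the constants
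$$\mc C(\rho):=\inf\ \limsup_{r\to\infty}\frac{m_u(r)}{M_u(r)},\qquad
\mc C_\infty:=\inf\ \limsup_{r\to\infty}\frac{m_u(r)}{M_u(r)\log\log M_u(r)}.$$
Here $u=\log|f|$, and $f$ runs over the entire functions of order $\rho$ in the first infimum and over all non-constant entire functions in the second.

The theorem of Wiman and Valiron says that $\mc C(\rho)=\cos\pi\rho$ for $0<\rho\leq1$ (see [7, Chapter 6]). Wiman conjectured that the lower bound $-1$ holds for all orders. This is true if the minimum is replaced by the values of $u$ on a ray (Beurling [1]) or on a path going to infinity (Hayman and Kjellberg [8]). The conjecture itself was disproved by Hayman [6], who showed that
$$-2.19\log\rho<\mc C(\rho)<-0.09\log\rho\quad(\rho\hbox{ large}),\qquad -2.19\leq\mc C_\infty\leq-0.09.$$
Later Fryntov [5] gave subharmonic counterexamples of every order $\rho>1$. The problem of finding $\mc C_\infty$ and the asymptotic behaviour of $\mc C(\rho)/\log\rho$ is recorded in Hayman's list [9, Chapter 2]. As far as we know, the constants $2.19$ and $0.09$ have not been improved.

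The purpose of this paper is to solve this problem. We prove that
\begin{equation}\label{eq:main1}
\mc C_\infty=-2,
\end{equation}
and that, as $\rho\to\infty$,
\begin{equation}\label{eq:main2}
\mc C(\rho)=-2\log\rho+2\log\log\log\rho+O(1).
\end{equation}
The lower bounds are Corollary \ref{cor:infinite} and Theorem \ref{thm:finite}. The matching examples are Theorems \ref{thm:exfinite} and \ref{thm:exinfinite}. We do not determine $\mc C(\rho)$ for any individual $\rho>1$.

Hayman already related the problem to the number of zeros that a function can have in a small disc. In Zeriahi's minimum principle for compact classes of plurisubharmonic functions [12], which was our starting point, the same role is played by the largest Lelong number of the class. We compute this number for the class which is relevant here. If $u(0)=0$ and $u\leq|z|^\rho$ with $\rho\geq1$, then the Lelong number of $u$ at a point of the unit circle is at most $2$, whatever $\rho$ may be. The extremal function is the square of the primary factor $(1-\zeta)e^\zeta$ in the variable $\zeta=z^{\rho/2}$. A circle has room for about $\rho$ such singularities, and Cartan's method of excluding discs [3] then gives the term $2\log\rho$.

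The triple logarithm in (\ref{eq:main2}) has a different origin. An almost extremal singularity forbids any other one in a long region stretching from it towards the origin. Thus these singularities cannot be packed at all radii with the density that a single circle allows.

For the examples we dig holes in a radial subharmonic function, and we pass to entire functions by H\"ormander's theorem. This scheme is well known, and the profile of our holes is the one used for multiple zeros in the Fock space (see for instance [2]).

In the last section we return to several variables, and find the optimal constant in the minimum principle of [12] for plurisubharmonic functions with $u(0)=0$ and $u\leq|z|^\rho$.

\section{The classical minimum principle}

We collect here the three known results used in the proof of (\ref{eq:main1}) and (\ref{eq:main2}). Throughout, $C$ denotes positive absolute constants, which may change from line to line, and $B(w,t)$ is an open disc. The Riesz measure of a subharmonic function $v$ is $(2\pi)^{-1}\Delta v$.

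The first result is the classical minimum principle (see [11, Chapter I] for holomorphic functions and [12, Corollary 6.4] in general). If $u$ is subharmonic on $\C$ and $u(0)=0$, then for all $R>0$ and all small $\eta>0$,
\begin{equation}\label{eq:classical}
u(z)\geq-\log(C/\eta)\,M_u(2eR)
\end{equation}
for $|z|\leq R$ outside a union of discs whose radii have sum at most $\eta R$.

The second is the existence of P\'olya peaks [4]. Let $u$ be a non-constant subharmonic function on $\C$, and let $\rho$ be a real number between the lower order and the order of $u$, both included. Then there are $r_k\to\infty$ and $\vep_k\to0$ such that
\begin{equation}\label{eq:peaks}
M_u(r)\leq(1+\vep_k)(r/r_k)^\rho M_u(r_k)\quad\hbox{for}\quad\vep_k\leq r/r_k\leq1/\vep_k.
\end{equation}

The third is H\"ormander's theorem [10, Theorem 4.4.4]. If $u$ is subharmonic on $\C$ and bounded near $0$, there is an entire function $f$ with $f(0)=1$ and $\int|f|^2e^{-2u}(1+|z|^2)^{-3}<\infty$. The mean value inequality for $|f|^2$ then gives
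\begin{equation}\label{eq:hormander}
\log|f(z)|\leq\sup_{B(z,|z|^{-2})}u+5\log|z|+O(1),\qquad z\to\infty.
\end{equation}

In proving lower bounds on $\C$ we may assume that $u(0)=0$. Indeed, we can replace $u$ in the unit disc by its Poisson integral and add a constant. Since $M_u(r)\to\infty$, this does not change the upper limits under study. All the circular means of $u$ are then non-negative.

\section{A formula of Carleman type}

Write $w=x+iy$. The map $w\mapsto\xi=e^{w/2}-1$ is conformal from the domain
$$\W:=\{2\log(1+\xi)\ ;\ |\xi|<1\}\subset\{x<2\log2,\ |y|<\pi\}$$
onto the unit disc. The boundary point of $\W$ which corresponds to $\xi=e^{i\theta}$ is
$$w_\theta:=x_\theta+i\theta,\qquad x_\theta:=2\log|1+e^{i\theta}|,\qquad|\theta|<\pi.$$
The image of $d\theta/2\pi$ under $\theta\mapsto x_\theta$ is a probability measure with density $k(s)=\pi^{-1}e^{s/2}(4-e^s)^{-1/2}$ on $s<2\log2$. It satisfies
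\begin{equation}\label{eq:k}
\int s\,k(s)\,ds=0,\qquad\int s^2k(s)\,ds<\infty,\qquad k(s)\geq\frac{e^{s/2}}{2\pi}\ \ (s\leq0).
\end{equation}
The first identity holds because $\log|1+e^{i\theta}|$ has mean value zero.

Consider the Poisson kernel of $\W$ with pole at infinity,
$$\Pi(w):=\frac{1-|\xi|^2}{|1+\xi|^2}=2e^{-x/2}\cos(y/2)-1,\qquad w\in\W,$$
and extend it by $0$ outside $\W$. In the strip $|y|<\pi$, it is the positive part of the last expression. Note that $\Pi(0)=1$, and that $0<\Pi<2$ on $B(0,1/2)$.

Fix a smooth function $\chi_0:\R\to[0,1]$ which equals $0$ for $x\leq0$ and $1$ for $x\geq1$. For $X\geq3$, put $\chi(x):=\chi_0(x+X)$.

\begin{lem}\label{lem:carleman}
Let $v$ be subharmonic on $\C$ with Riesz measure $\mu$. Assume that $\int_{-\pi}^\pi|v(x+iy)|\,dy\leq Ke^x$ for $-X\leq x\leq1-X$. Then
$$\Bigl|\int\chi\,\Pi\,d\mu-\frac1\pi\int_{-\pi}^\pi\chi(x_\theta)\,e^{-x_\theta}v(w_\theta)\,d\theta\Bigr|\leq CKe^{-X/2}.$$
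\end{lem}

\demo The function $\Pi$ is harmonic off $\partial\W$. In the variable $\xi$, its inner normal derivative at $e^{i\theta}$ is $2|1+e^{i\theta}|^{-2}=2e^{-x_\theta}$. By conformal invariance, $\Delta\Pi$ is the measure $2e^{-x_\theta}d\theta$ on $\partial\W$.

The function $\chi\Pi$ is Lipschitz with compact support, and
$$\Delta(\chi\Pi)=\chi\,\Delta\Pi+2\chi'\,\partial_x\Pi+\chi''\,\Pi.$$
We have $2\pi\int\chi\Pi\,d\mu=\int v\,\Delta(\chi\Pi)$. This is clear for smooth $v$, and it follows in general by taking a decreasing sequence of regularizations. The terms containing $\chi'$ and $\chi''$ are supported in $\{-X\leq x\leq1-X,\ |y|\leq\pi\}$. There $|\Pi|+|\nabla\Pi|\leq Ce^{X/2}$, so they contribute at most $Ce^{X/2}Ke^{-X}$. \fin

If $v\leq e^x$, the boundary term is at most $\frac1\pi\int d\theta=2$. This is where the constant $2$ comes from.

\section{A lower bound for subharmonic functions on a cylinder}

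In this section $\rho\geq\rho_0$, where $\rho_0$ is an absolute constant, large enough for the numerical inequalities used here and in Sections 6 and 7. Put $\ell:=\log\rho$.

\begin{defn}
A subharmonic function $v$ on $\C$ with period $2\pi i\rho$ is admissible if
$$v(x+iy)\leq e^x\quad\hbox{and}\quad\int_0^{2\pi\rho}v(x+iy)\,dy\geq0\qquad\hbox{for }|x|\leq10\ell.$$
\end{defn}

Let $v$ be admissible, with Riesz measure $\mu$. We regard $\nu:=e^{-x}\mu$ as a measure on the cylinder $\C/2\pi i\rho\,\mathbb Z$. Since $|v|=2v^+-v$, we have
\begin{equation}\label{eq:L1}
\int_0^{2\pi\rho}|v(x+iy)|\,dy\leq4\pi\rho\,e^x,\qquad|x|\leq10\ell.
\end{equation}
To measure how far the maximum of $v$ is from $e^x$, put
$$\psi(x):=1-e^{-x}\sup_yv(x+iy)\in[0,1]\quad\hbox{for }|x|\leq10\ell,$$
and $\psi(x):=0$ for other $x$. Put also
$$\bar\psi(x):=\int\psi(x+s)\,k(s)\,ds.$$
With a point $w_0=x_0+iy_0$ we associate a local mass and the logarithm of a maximal function:
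$$\vt(w_0):=e^{-x_0}\int_{B(w_0,1/2)}\Pi(w-w_0)\,d\mu(w),$$
$$\la(w_0):=\log\max\Bigl\{2,\ \sup_{0<t\leq1/2}\frac{\nu(B(w_0,t))}t\Bigr\}.$$
Both functions are lower semicontinuous. We take $X=7\ell$ in the definition of $\chi$.

\begin{lem}\label{lem:local}
If $|x_0|\leq2\ell$, then $\nu(B(w_0,1))\leq C$ and
\begin{equation}\label{eq:mass}
\vt(w_0)\leq e^{-x_0}\int\chi(x-x_0)\,\Pi(w-w_0)\,d\mu(w)\leq2-2\bar\psi(x_0)+C\rho^{-2}.
\end{equation}
If moreover $\la(w_0)<\infty$, then
\begin{equation}\label{eq:point}
v(w_0)\geq-e^{x_0}\bigl(C+\vt(w_0)\,\la(w_0)\bigr).
\end{equation}
\end{lem}

\demo Let $v_0(w):=e^{-x_0}v(w_0+w)$, and let $\mu_0$ be its Riesz measure. By (\ref{eq:L1}), Lemma \ref{lem:carleman} applies to $v_0$ with $K=4\pi\rho$. It gives
\begin{equation}\label{eq:identity}
\int\chi\,\Pi\,d\mu_0=\frac1\pi\int_{-\pi}^\pi\chi(x_\theta)\,e^{-x_\theta}v_0(w_\theta)\,d\theta+O(\rho^{-2}).
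\end{equation}
The integrand on the right is at most $1-\psi(x_0+x_\theta)$. This proves (\ref{eq:mass}).

The left side of (\ref{eq:identity}) is non-negative, and the integrand on the right is at most $1$. Hence $v_0(w_\theta)\geq-C$ for some $|\theta|\leq\pi/2$, and for such $\theta$ we have $|w_\theta|\leq2$. As $v_0\leq e^6$ on $B(0,6)$, the mean value inequality on $B(w_\theta,4)$ shows that $\int_{B(0,2)}|v_0|\leq C$. It follows that $\mu_0(B(0,1))\leq C$, which gives the bound on $\nu$. It also follows that the mean of $v_0$ on the unit circle is at least $-C$. By Jensen's formula,
$$v_0(0)\geq-C-\int_0^1\mu_0(B(0,t))\,\frac{dt}t.$$

We estimate the integrand in two ways. Since $\Pi\geq1-C|w|$ on $B(0,1/2)$ and $\mu_0(B(0,1))\leq C$,
$$\mu_0(B(0,t))\leq\vt(w_0)+Ct\qquad(0<t\leq1).$$
On the other hand, with $\tau:=e^{-\la(w_0)}\leq1/2$,
$$\mu_0(B(0,t))\leq2\nu(B(w_0,t))\leq2t/\tau\qquad(0<t\leq\tau).$$
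Using the second bound on $]0,\tau]$ and the first on $[\tau,1]$, we obtain (\ref{eq:point}). \fin

The next lemma is the usual exclusion argument. For a subset $S$ of the cylinder, we write $S'$ for its open $1/2$-neighbourhood.

\begin{lem}\label{lem:cover}
For $s\geq1$, the set $\{\mathrm{Re}\,w\ ;\ w\in S,\ \la(w)>s\}$ has outer measure at most $10\,e^{-s}\nu(S')$. In particular, put $\Lambda(x):=\sup_y\la(x+iy)$. Then for every interval $I\subset[-\ell,\ell]$ of length $|I|\geq1$,
\begin{equation}\label{eq:weak}
|\{x\in I\ ;\ \Lambda(x)>s\}|\leq C\rho\,|I|\,e^{-s}.
\end{equation}
\end{lem}

\demo Each $w\in S$ with $\la(w)>s$ is the centre of a disc of radius $t\leq1/2$ such that $t<e^{-s}\nu(B(w,t))$. By Vitali's lemma on the cylinder, we can select disjoint discs among these which cover all such points after their radii are multiplied by $5$. The selected discs lie in $S'$, so their radii have sum at most $e^{-s}\nu(S')$. This proves the first assertion.

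If $S=\{x\in I\}$, then $S'$ is covered by $C\rho|I|$ unit discs, and each has $\nu$-measure at most $C$ by Lemma \ref{lem:local}. This gives (\ref{eq:weak}). \fin

We now show that the points where (\ref{eq:mass}) is almost an equality are sparse. Put
$$L:=\frac1{10}\log\ell,$$
and call a point $w$ {\it heavy} if $\vt(w)>2-\ell^{-1/2}$.

\begin{lem}\label{lem:heavy}
Let $I\subset[-\ell,\ell]$ be an interval of length $L$, and let $H$ be the set of heavy points with real part in $I$. Then $\nu(H')\leq C\rho$.
\end{lem}

\demo Suppose that $w_0,w_1\in H$, with $|y_0-y_1|\leq1$ and $d:=x_0-x_1\geq3$. Since $\vt(w_1)\geq1$, we have $\mu(B(w_1,1/2))\geq e^{x_1}/2$. For $w\in B(w_1,1/2)$ we have $\chi(x-x_0)=1$ and
$$\Pi(w-w_0)\geq2\cos(3/4)\,e^{(d-1/2)/2}-1\geq\frac12e^{d/2}.$$
The discs $B(w_0,1/2)$ and $B(w_1,1/2)$ are disjoint, and $d\leq L$. Hence (\ref{eq:mass}) yields
$$2+C\rho^{-2}\geq\vt(w_0)+\frac14e^{-d/2}>2-\ell^{-1/2}+\frac14\ell^{-1/20},$$
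which is impossible for $\rho\geq\rho_0$.

Now divide the cylinder into at most $7\rho$ horizontal bands of height at most $1$. In each band, the real parts of the points of $H$ lie in an interval of length $3$. So $H'$ is covered by $C\rho$ unit discs, and we conclude by Lemma \ref{lem:local}. \fin

\section{The minimum principle for functions of arbitrary growth}

We need radii near which the maximum is dominated by a power of $r$, with an exponent that is not too large. The following lemma is a variant of the growth lemmas of Wiman--Valiron theory.

\begin{lem}\label{lem:growth}
Let $\phi:[s_0,\infty[\,\to[1,\infty[$ be continuous and tend to $\infty$, and let $0<\vep<1$. There are $s_k\to\infty$ and $\rho_k>0$ with the following properties, where $\phi_k:=\phi(s_k)$. We have $\rho_k\leq\phi_k^{1+\vep}$, and
$$\phi(s_k+x/\rho_k)\leq\phi_k+x+\vep$$
whenever $|x|\leq20\log\phi_k$ and $s_k+x/\rho_k\geq s_0$.
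\end{lem}

\demo Let $s_k$ minimize $\phi(s)^{-\vep}+s/k$ on $[s_0,\infty[$. The minimum tends to $0$ as $k\to\infty$, so $s_k\to\infty$. Put $\rho_k:=\phi_k^{1+\vep}/(k\vep)$, which is at most $\phi_k^{1+\vep}$ for large $k$. By minimality,
$$\phi(s_k+x/\rho_k)^{-\vep}\geq\phi_k^{-\vep}-\frac x{k\rho_k}=\phi_k^{-\vep}\Bigl(1-\frac{\vep x}{\phi_k}\Bigr).$$
For $|x|\leq20\log\phi_k$ and $k$ large, this gives
$$\phi(s_k+x/\rho_k)\leq\phi_k(1-\vep x/\phi_k)^{-1/\vep}=\phi_k+x+O(x^2/\phi_k).$$
The last term tends to $0$ uniformly, so it suffices to discard finitely many $k$. \fin

The main result of this section is no harder in $\C^n$ than in $\C$. We write $M_u(r)$ for the maximum of $u$ on the sphere of radius $r$, and $\sigma$ for the normalized area measure on the unit sphere $\partial\B$.

\begin{thm}\label{thm:infinite}
Let $u$ be a non-constant plurisubharmonic function on $\C^n$ with $u(0)=0$. For every $\vep>0$ there are arbitrarily large $r$ such that
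$$\inf_{t\in\C,\ |t|=r}u(t\zeta)\geq-(2+\vep)\,M_u(r)\log\log M_u(r)$$
for all $\zeta\in\partial\B$ outside a set of $\sigma$-measure at most $\vep$.
\end{thm}

\demo We may assume that $\vep$ is small, and it is enough to obtain the constant $2+C\vep$. Apply Lemma \ref{lem:growth} to $\phi(s):=\log M_u(e^s)$. Put $r_k:=e^{s_k}$ and $M_k:=M_u(r_k)$, and let $k$ be large. Below, $C_\vep$ denotes constants depending only on $\vep$.

Suppose first that $\rho_k\geq\rho_0$. For $\zeta\in\partial\B$ put
$$v_\zeta(w):=\frac{u(r_ke^{w/\rho_k}\zeta)}{e^\vep M_k}.$$
We have $10\log\rho_k\leq20\log\phi_k$, and $(\log\rho_k)/\rho_k$ is bounded. So Lemma \ref{lem:growth} and the condition $u(0)=0$ show that $v_\zeta$ is admissible for $\rho=\rho_k$.

Take $s=\log(C\rho_k/\vep^2)$ in (\ref{eq:weak}), and use (\ref{eq:mass}) and (\ref{eq:point}). We obtain
\begin{equation}\label{eq:line}
\inf_yv_\zeta(x+iy)\geq-e^x(2\log\rho_k+C_\vep)
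\end{equation}
for all $x\in[0,1]$ outside a set of measure at most $\vep^2$. The set of pairs $(\zeta,x)$ for which (\ref{eq:line}) fails is open, because $u$ is upper semicontinuous. By Fubini's theorem, there is $x\in[0,\vep]$ such that (\ref{eq:line}) holds for all $\zeta$ outside a set of measure at most $\vep$.

Put $r:=r_ke^{x/\rho_k}$. Since $\log\rho_k\leq(1+\vep)\log\log M_k$, for these $\zeta$ we have
$$\inf_{|t|=r}u(t\zeta)\geq-e^{2\vep}M_k\bigl(2(1+\vep)\log\log M_k+C_\vep\bigr).$$
This is the required bound, because $M_k\leq M_u(r)$ and $M_k\to\infty$.

Suppose now that $\rho_k<\rho_0$. Then Lemma \ref{lem:growth} gives $M_u(4er_k)\leq CM_k$. Apply (\ref{eq:classical}) on each complex line through $0$, with $R=2r_k$ and $\eta=\vep/4$. For each $\zeta$ we get $\inf_{|t|=r}u(t\zeta)\geq-C_\vep M_k$ for all $r\in[r_k,2r_k]$ outside a set of measure at most $\vep r_k$. Fubini's theorem concludes the proof as before. \fin

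When $n=1$ and $\vep<1$, the exceptional set of directions is empty. With the normalization of Section 2, we obtain the lower bound in (\ref{eq:main1}).

\begin{cor}\label{cor:infinite}
Every non-constant subharmonic function $u$ on $\C$ satisfies
$$\limsup_{r\to\infty}\frac{m_u(r)}{M_u(r)\log\log M_u(r)}\geq-2.$$
\end{cor}

\section{The minimum principle for functions of finite order}

At a P\'olya peak, Lemmas \ref{lem:local} and \ref{lem:cover} already give $\mc C(\rho)\geq-2\log\rho-C$. To gain the triple logarithm we must average over a long interval, on which $M_u$ need not be close to a power of $r$. The function $\psi$ was introduced to control this irregularity.

\begin{thm}\label{thm:finite}
Let $\rho\geq\rho_0$. Let $u$ be a subharmonic function on $\C$ whose lower order is at most $\rho$ and whose order is at least $\rho$. Then
$$\limsup_{r\to\infty}\frac{m_u(r)}{M_u(r)}\geq-2\log\rho+2\log\log\log\rho-C.$$
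\end{thm}

\demo We may assume that $u(0)=0$. Put $\ell_0:=\ell-\log L$, so that $\ell_0=\log\rho-\log\log\log\rho+\log10$. Suppose that $m_u(r)<-A\,M_u(r)$ for all large $r$. We must show that $A\leq2\ell_0+C$, so we may assume that $A\geq2\ell_0$.

Take a P\'olya peak (\ref{eq:peaks}) with $k$ large, and put
$$v(w):=\frac{u(r_ke^{w/\rho})}{(1+\vep_k)M_u(r_k)}.$$
Then $v$ is admissible and $\psi(0)\leq1/\ell$. For each $x\in[-\ell,\ell]$ there is a point $w(x)$ with real part $x$ at which $v<-A(1-\psi(x))e^x$. By (\ref{eq:point}), whenever $\Lambda(x)<\infty$ we have
\begin{equation}\label{eq:bad}
A(1-\psi(x))\leq C+\vt(w(x))\,\la(w(x)).
\end{equation}
By (\ref{eq:weak}), this holds for almost every $x$.

\medskip
{\it Step 1: the function $\psi$ is small to the left of the peak.} By (\ref{eq:weak}) there is $x\in[0,1/\ell]$ with $\Lambda(x)\leq\ell+\log\ell+C$. Since $M_u$ is increasing, $\psi(x)\leq\psi(0)+x\leq2/\ell$. Thus (\ref{eq:bad}) and (\ref{eq:mass}) give
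$$2\ell-2\log L-4\leq C+\bigl(2-2\bar\psi(x)+C\rho^{-2}\bigr)(\ell+\log\ell+C).$$
Hence $\bar\psi(x)\leq C\ell^{-1}\log\ell$. Put
$$\Psi(a):=\frac1L\int_a^{a+L}\psi(t)\,dt,\qquad a\in\R.$$
By the lower bound for $k$ in (\ref{eq:k}),
\begin{equation}\label{eq:flat}
\Psi(-L)\leq Ce^{L/2}\bar\psi(x)\leq C\ell^{-19/20}\log\ell\leq\ell^{-9/10}.
\end{equation}

\medskip
{\it Step 2: choice of the interval.} Let $a$ minimize the continuous function $\Psi(a)+(a+L)^2/\ell$ on $\R$. By (\ref{eq:flat}), $\Psi(a)\leq\ell^{-9/10}$ and $|a+L|\leq\ell^{1/20}$. In particular, $I:=[a,a+L]$ is contained in $[-\ell,\ell]$. For every real $s$, minimality gives
$$\Psi(a+s)\geq\Psi(a)-\frac{2(a+L)s+s^2}\ell.$$
Integrate this against $k(s)\,ds$. The linear term disappears by (\ref{eq:k}), and we get
\begin{equation}\label{eq:average}
\frac1L\int_I\bar\psi(x)\,dx\geq\Psi(a)-\frac C\ell.
\end{equation}

\medskip
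{\it Step 3: heavy points and other points.} Put $\gamma:=\ell^{-1/4}$ and
$$q(x):=2-2(1-\gamma)\bar\psi(x)+C\rho^{-2}\in\,]0,3],$$
with the constant $C$ of (\ref{eq:mass}). Let $H$ be as in Lemma \ref{lem:heavy}, and put
$$\Lambda_H(x):=\sup\{\la(w)\ ;\ w\in H,\ \mathrm{Re}\,w=x\},$$
with $\Lambda_H(x)=0$ if there is no such $w$. The functions $\Lambda$ and $\Lambda_H$ are lower semicontinuous on $I$.

Let $x\in I$ and $w=w(x)$. If $w$ is heavy, we use $\vt(w)\leq q(x)$, which follows from (\ref{eq:mass}). It gives
$$\vt(w)\la(w)\leq q(x)\,\ell_0+3(\Lambda_H(x)-\ell_0)^+.$$
If $w$ is not heavy, we combine (\ref{eq:mass}) and the bound $\vt(w)\leq2-\ell^{-1/2}$ with weights $1-\gamma$ and $\gamma$. This gives $\vt(w)\leq q(x)-\ell^{-3/4}$, and therefore
$$\vt(w)\la(w)\leq q(x)\,\ell-\ell^{1/4}+3(\Lambda(x)-\ell)^+\leq q(x)\,\ell_0+3(\Lambda(x)-\ell)^+.$$
Here we used $3\log L\leq\ell^{1/4}$. Thus, by (\ref{eq:bad}), almost everywhere on $I$ we have
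\begin{equation}\label{eq:both}
A(1-\psi)\leq C+q\,\ell_0+3(\Lambda_H-\ell_0)^++3(\Lambda-\ell)^+.
\end{equation}

\medskip
{\it Step 4: averaging.} By Lemmas \ref{lem:cover} and \ref{lem:heavy},
$$\int_I(\Lambda_H-\ell_0)^+dx\leq\int_{\ell_0}^\infty C\rho\,e^{-s}ds=CL.$$
By (\ref{eq:weak}),
$$\int_I(\Lambda-\ell)^+dx\leq\int_\ell^\infty C\rho L\,e^{-s}ds=CL.$$
Finally, (\ref{eq:average}) and the bound $\gamma\Psi(a)\leq1/\ell$ give
$$\frac1L\int_Iq\,dx\leq2(1-\Psi(a))+\frac C\ell.$$
Averaging (\ref{eq:both}) over $I$, we obtain
$$A(1-\Psi(a))\leq2\ell_0(1-\Psi(a))+C.$$
Since $\Psi(a)\leq1/2$, it follows that $A\leq2\ell_0+C$. \fin

\section{Entire functions with a small minimum modulus}

For $1/2\leq a\leq1$, put $\W_a:=\{w\in\W\ ;\ |\xi|<a\}$, where $\xi=e^{w/2}-1$ as before. Define
$$V_a(w):=|\xi|^2-a^2+2a^2\log(a/|\xi|)\quad\hbox{on }\W_a,\qquad V_a:=0\quad\hbox{elsewhere}.$$
For $a<1$ we have
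\begin{equation}\label{eq:box}
\W_a\subset\{2\log(1-a)<x<2\log2,\ |y|<\pi\}.
\end{equation}

\begin{lem}\label{lem:hole}
The function $V_a$ is non-negative, and of class $C^1$ outside the origin. It satisfies
$$\Delta V_a=e^x\mathbf 1_{\W_a}-4\pi a^2\delta_0,\qquad V_a(w)\geq2a^2\log\frac1{|w|}-2\quad(|w|\leq1/2).$$
\end{lem}

\demo The function $t^2-a^2+2a^2\log(a/t)$ decreases on $]0,a]$, and it vanishes together with its derivative at $t=a$. This gives the first assertion, and shows that $\Delta V_a$ has no mass on $\partial\W_a$. Moreover $\Delta|\xi|^2=4|d\xi/dw|^2=e^x$ and $\Delta\log|\xi|=2\pi\delta_0$ on $\W$.

If $|w|\leq1/2$, then $w\in\W_a$ and $|\xi|\leq|w|$. Since $-a^2+2a^2\log a\geq-2$, the inequality follows. \fin

Thus we may subtract $V_a$ from any function whose Laplacian is at least $e^x$ on $\W_a$, and the result is still subharmonic there. We shall do this in disjoint copies of $\W_a$, placed so that every large circle passes very close to one of the poles.

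\begin{thm}\label{thm:exfinite}
For every $\rho\geq\rho_0$ there is an entire function $f$, of order and lower order $\rho$, such that $u=\log|f|$ satisfies
$$\limsup_{r\to\infty}\frac{m_u(r)}{M_u(r)}\leq-2\log\rho+2\log\log\log\rho+C.$$
\end{thm}

\demo Put $a:=1-1/\ell$, $T:=2\log(2\ell)$ and $J:=\lfloor\rho\rfloor$. For integers $j\geq0$ let
$$w_j=x_j+iy_j:=\frac{jT}J+2\pi i\,(j\bmod J).$$
By (\ref{eq:box}), $\W_a$ lies in an open rectangle of length $T$ and height $2\pi$. So the sets $w_j+\W_a$ are pairwise disjoint on the cylinder $\C/2\pi i\rho\,\mathbb Z$. By Lemma \ref{lem:hole}, the function
$$v(w):=e^x-\sum_{j\geq0}e^{x_j}V_a(w-w_j)$$
is subharmonic on this cylinder. Hence $U(z):=v(\rho\log z)$, which equals $|z|^\rho$ near $0$, is subharmonic on $\C$. It satisfies $U\leq|z|^\rho$.

Given $x\geq0$, choose $j$ with $x\leq x_j<x+T/J$. If $|w-(x+iy_j)|\leq T/J$, then $|w-w_j|\leq2T/J$. By Lemma \ref{lem:hole},
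$$v(w)\leq e^x\Bigl(4-2a^2\log\frac J{2T}\Bigr)\leq e^x\Bigl(8-2\log\frac J{2T}\Bigr)\leq-A\,e^x,$$
where $A:=2\log\rho-2\log\log\log\rho-C>0$. In the second inequality we used $1-a^2\leq2/\ell$ and $\log(J/2T)\leq\ell$.

Thus every circle $|z|=r$ with $r$ large contains a point $z$ such that $U\leq-Ar^\rho$ on $B(z,r^{-2})$. Let $f$ be the entire function associated with $U$ by (\ref{eq:hormander}), and let $u=\log|f|$. Then
$$M_u(r)\leq(1+o(1))\,r^\rho,\qquad m_u(r)\leq-(A+o(1))\,r^\rho.$$
In particular $f$ is not constant, and the upper limit of $m_u/M_u$ is at most $-A$.

Finally, by (\ref{eq:classical}), every interval $[R/2,R]$ contains a radius $r$ with $m_u(r)\geq-CM_u(2eR)$. So $M_u(R)/R^\rho$ is bounded away from $0$ for large $R$, and $f$ has order and lower order $\rho$. \fin

Theorems \ref{thm:finite} and \ref{thm:exfinite} prove (\ref{eq:main2}). The next theorem completes the proof of (\ref{eq:main1}).

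\begin{thm}\label{thm:exinfinite}
There is an entire function $f$ such that $u=\log|f|$ satisfies
$$\limsup_{r\to\infty}\frac{m_u(r)}{M_u(r)\log\log M_u(r)}=-2.$$
\end{thm}

\demo Let $r_1$ be large, and put
$$r_{j+1}:=r_j+\frac{(\log r_j)^3}{r_j},\qquad a_j:=1-r_j^{-1/4}.$$
Then $r_j\to\infty$, and $\W_{a_j}\subset B(0,\log r_j)$ by (\ref{eq:box}).

We choose points $z_j=r_je^{it_j}$ inductively so that the discs $B(z_j,\log r_j)$ are disjoint. This is possible for the following reason. At most $Cr_j/(\log r_j)^2$ earlier indices $i$ satisfy $r_j-r_i\leq2\log r_j$. Each of them forbids an arc of length at most $C\log r_j$ on the circle $|z|=r_j$. If $r_1$ is large, these arcs do not cover the circle.

Now put
$$U(z):=e^{|z|}-\sum_{j\geq1}e^{r_j}\,V_{a_j}(e^{-it_j}z-r_j).$$
We have $\Delta e^{|z|}\geq e^{|z|}\geq\exp\mathrm{Re}(e^{-it_j}z)$ for every $j$. So Lemma \ref{lem:hole} shows that $U$ is subharmonic. It satisfies $U\leq e^{|z|}$, with equality near $0$.

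Given a large $r$, choose $j$ with $r_{j-1}<r\leq r_j$. If $|z-re^{it_j}|\leq r^{-2}$, then $|z-z_j|\leq2(\log r)^3/r$. Therefore
$$U(z)\leq e^r\Bigl(4-2a_j^2\log\frac r{2(\log r)^3}\Bigr)=-(2+o(1))\,e^r\log r.$$
Let $f$ be associated with $U$ by (\ref{eq:hormander}), and let $u=\log|f|$. Then
$$M_u(r)\leq(1+o(1))\,e^r,\qquad m_u(r)\leq-(2+o(1))\,e^r\log r.$$
So $f$ is not constant, and the upper limit in the statement is at most $-2$. It is at least $-2$ by Corollary \ref{cor:infinite}. \fin

\section{A minimum principle for plurisubharmonic functions of given growth}

For $\rho\geq1$, consider the class
$$\mc U_\rho:=\{u\in PSH(\C^n)\ ;\ u(0)=0,\ u(z)\leq|z|^\rho\}.$$
It is compact in $L^1_{loc}$ by the usual compactness theorem and Hartogs' lemma. We write $\vt_u(z)$ for the Lelong number of $u$ at $z$. Jensen's formula gives $\vt_u\leq e\rho$ on the closed unit ball $\overline\B$, and this is also the constant provided by the three-circle minimum principle [12, Theorem 6.3]. The true bound does not depend on $\rho$.

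\begin{thm}\label{thm:lelong}
If $\rho\geq1$ and $u\in\mc U_\rho$, then $\vt_u(z)\leq2|z|^\rho$ for all $z\neq0$. For each $z\neq0$, equality holds for some $u\in\mc U_\rho$.
\end{thm}

\demo Put $v(w):=|z|^{-\rho}u(e^{w/\rho}z)$. Lelong numbers do not decrease under restriction to a line, so the Riesz measure $\mu$ of $v$ satisfies $\mu(\{0\})\geq|z|^{-\rho}\vt_u(z)$. For all $x$ we have $v\leq e^x$, and the inequality in (\ref{eq:L1}) holds. Since $\rho\geq1$, Lemma \ref{lem:carleman} applies with $K=4\pi\rho$ and any $X$. It gives
$$\mu(\{0\})\leq\int\chi\,\Pi\,d\mu\leq2+C\rho\,e^{-X/2}.$$
The inequality follows on letting $X\to\infty$.

For the equality, put $U(t):=|t|^\rho-V_1(\rho\log t)$ for $t\in\C\setminus\{0\}$, with the principal logarithm. By Lemma \ref{lem:hole}, $U$ is subharmonic and has mass $2$ at $t=1$. Where $\rho\log t\in\W$, we have
$$U(t)=2\log|(1-\zeta)e^\zeta|,\qquad\zeta=t^{\rho/2}.$$
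So $U$ extends continuously by $U(0)=0$, and it is subharmonic on $\C$. For $b>0$, the function $u(z):=b^\rho U(z_1/b)$ belongs to $\mc U_\rho$ and has Lelong number $2b^\rho$ at $(b,0,\dots,0)$. A unitary change of coordinates gives the general case. \fin

According to [12, Theorem 6.1], a compact class of plurisubharmonic functions satisfies the estimate of the next corollary on a compact set as soon as $\kappa$ exceeds the supremum of its Lelong numbers on that set. Theorem \ref{thm:lelong} gives the exact threshold for $\mc U_\rho$.

\begin{cor}
Let $\rho\geq1$ and $\kappa>2$. There are $K,\eta_0>0$, depending on $n,\rho,\kappa$, with the following property. For $0<\eta\leq\eta_0$, $0<\alpha\leq2$ and $u\in\mc U_\rho$, we have
$$u(z)\geq-\kappa\log(K/\eta)$$
for all $z\in\overline\B$ outside a union of balls whose radii satisfy $\sum_jr_j^{2n-2+\alpha}\leq K\eta^\alpha/\alpha$. The statement is false for every $\kappa<2$.
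\end{cor}

\demo Since $u(0)=0$, the Lelong number at the origin vanishes. So the first assertion follows from Theorem \ref{thm:lelong} and the result just quoted.

For the second, take $u(z)=b^\rho U(z_1/b)$ with $0<b<1$. The exceptional set contains the points of $\B$ where $|z_1-b|<c\,\eta^{\kappa/(2b^\rho)}$, for some $c>0$ independent of $\eta$. Its volume is therefore at least $c'\eta^{\kappa/b^\rho}$ with $c'>0$. The estimate with $\alpha=2$ then forces $\kappa\geq2b^\rho$. Now let $b\to1$. \fin

\noindent{\bf Problem:} Does the bounded term in (\ref{eq:main2}) have a limit as $\rho\to\infty$?

\begin{thebibliography}{99}

\bibitem{1} A. Beurling, {\it Some theorems on boundedness of analytic functions}, Duke Math. J. 16 (1949), 355--359.

\bibitem{2} A. Borichev, A. Hartmann, K. Kellay and X. Massaneda, {\it Geometric conditions for multiple sampling and interpolation in the Fock space}, Adv. Math. 304 (2017), 1262--1295.

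\bibitem{3} H. Cartan, {\it Sur les syst\`emes de fonctions holomorphes \`a vari\'et\'es lin\'eaires lacunaires et leurs applications}, Ann. Sci. \'Ecole Norm. Sup. (3) 45 (1928), 255--346.

\bibitem{4} D. Drasin and D. F. Shea, {\it P\'olya peaks and the oscillation of positive functions}, Proc. Amer. Math. Soc. 34 (1972), 403--411.

\bibitem{5} A. Fryntov, {\it A counterexample concerning the maximum and minimum of a subharmonic function}, Proc. Amer. Math. Soc. 122 (1994), 97--103.

\bibitem{6} W. K. Hayman, {\it The minimum modulus of large integral functions}, Proc. London Math. Soc. (3) 2 (1952), 469--512.

\bibitem{7} W. K. Hayman, {\it Subharmonic Functions}, Vol. 2, Academic Press, 1989.

\bibitem{8} W. K. Hayman and B. Kjellberg, {\it On the minimum of a subharmonic function on a connected set}, in Studies in Pure Mathematics, Birkh\"auser, 1983, 291--322.

\bibitem{9} W. K. Hayman and E. F. Lingham, {\it Research Problems in Function Theory}, Fiftieth Anniversary Edition, Springer, 2019; arXiv:1809.07200.

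\bibitem{10} L. H\"ormander, {\it An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem{11} B. Ya. Levin, {\it Distribution of Zeros of Entire Functions}, Amer. Math. Soc., 1980.

\bibitem{12} A. Zeriahi, {\it A minimum principle for plurisubharmonic functions}, Indiana Univ. Math. J. 56 (2007), 2671--2696. Theorem numbers refer to arXiv:math/0701098.

\end{thebibliography}

\end{document}
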